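# Instance-optimal embeddings into trees are hard to approximate

Claude

*Autonomous unpublished manuscript*

**Abstract.** The least distortion with which a given metric embeds probabilistically into hierarchically separated trees (HSTs) can be approximated within a constant factor, and this extends to embeddings with outliers. We show that neither result extends to general trees unless P = NP. For every $K$ and $\eta>0$ there is a constant $c$ for which it is NP-hard to distinguish $n$-point metrics that embed probabilistically into trees with distortion $c$ from those that need distortion more than $Kc$ even after $n^{1-\eta}$ points are discarded. We also show that the Minimum Cost Communication Tree problem, the metric case of Hu's optimum communication spanning tree problem, has no constant-factor approximation.

Both results build on the recent proof of the Unique Games Conjecture. The main new component is a geometric inequality which says that a tree can keep many paths straight only by acting as an online rounding algorithm.

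## 1 Introduction

Every $n$-point metric embeds probabilistically into trees with distortion $O(\log n)$, and some metrics require this much [Bar96, FRT04]. A particular metric may do far better, and an algorithm that reduces its input to a tree would benefit from finding the better embedding. Munagala, Sankar and Taylor [MST23] showed how to do so, up to a constant factor, when the target trees are HSTs. Chawla, Filtser, Sheridan and Trachtenberg [CFST26] added outliers: if all but $k$ points embed into HSTs with distortion $c$, their algorithm embeds all but $O(k\log k)$ points with distortion $O(c)$.

The restriction to HSTs can cost the entire gain. A path is a tree, yet it needs distortion $\Omega(\log n)$ in HSTs. **This paper asks whether the best probabilistic embedding into arbitrary trees can also be approximated within a constant factor.** The answer is no, even with many outliers.

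**Theorem 1.1 (Tree distortion is hard to approximate).** *For every $K\ge1$ there is a constant $c_K$ such that, for every $\eta>0$, it is NP-hard to distinguish the following cases for an $n$-point metric $X$.*

- *Yes: $X$ embeds probabilistically into trees with distortion at most $c_K$.*
- *No: no subset obtained by deleting at most $n^{1-\eta}$ points of $X$ embeds probabilistically into trees with distortion at most $Kc_K$.*

The companion optimization problem is the Minimum Cost Communication Tree (MCCT) problem, which is the main application in [CFST26]. Given a metric and demands between its points, it asks for a spanning tree minimizing the demand-weighted sum of distances. It goes back to Hu [Hu74].

**Theorem 1.2 (MCCT is hard to approximate).** *For every $K\ge 1$, it is NP-hard to approximate MCCT within a factor $K$.*

Both theorems rely on the proof of Khot's Unique Games Conjecture [Kho02] in the preprint [OAI26]. Theorem 1.2 uses only the statement of the conjecture. Theorem 1.1 needs a version in which every individual constraint is nearly satisfied. We derive this version in Appendix B from the soundness of the test constructed in [OAI26], which we state there and do not reprove.

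**Technical contribution: a tree must round online.** Take a graph of large girth and subdivide each edge $q$ times. Our points are words whose letters are vertices of this graph. Each letter can be rounded at random to an endpoint of its subdivided edge, and the rounded words form a tree under the prefix order. If $q/2$ letters each move by one step, the law of the rounded word changes by only $O(1/\sqrt q)$ in total variation.

We show that no single tree can imitate this. If the prefixes of a word lie along a geodesic, the tree has in effect committed to each letter before seeing the next. Each moved letter then separates the two words with probability $\Omega(1/q)$, so they end up separated with constant probability. The tree can escape by bending the path of prefixes, but it must do so at many scales, and these costs add up.

**Hiding the randomness in a unique game.** We replace each word by a cloud of points indexed by a long code. A good labeling of a unique game lets the points of a cloud realize the random rounding inside one tree. If there is no good labeling, a cheap tree must keep most clouds together, and the online lower bound applies. This proves Theorem 1.2.

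**From demands to distortion.** Distortion gives every pair the same allowance, whereas our pairs have very different stretches. We equalize them by shortening some edges and recursively substituting the construction for the others.

### 1.1 Related work

MCCT is NP-hard even with uniform demands [JLR78], although that case has an approximation scheme [WLB+00]. For general demands, [FRT04] gives an $O(\log n)$-approximation. We are not aware of earlier super-constant hardness for MCCT on metrics or for the optimal probabilistic tree distortion. Instance-optimal deterministic embeddings into trees are studied in [BIS07]. Aliaga and Medina [AM26] relate probabilistic tree distortion to random partitions.

Several of our tools are borrowed.

- The use of long codes to turn a fractional solution into a hardness result follows Manokaran, Naor, Raghavendra and Schwartz [MNRS08]. Chen and Zhu [CZ26] recently applied their theorem to 0-extension. There the target metric is part of the input, while here the solution chooses it.
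- Lemma 3.5 is a form of the sparsest cut analyses of [CKKRS06, KV15].
- The square-root saving in Lemma 3.2 is the one behind Raz's counterexample to strong parallel repetition [Raz11].
- Telescoping path lengths across scales is coarse differentiation [EFW12, LR10], and recursive edge substitution appears in [GNRS04, LR10].
- Randomizing an honest proof to protect every constraint goes back to Feige and Kilian [FK98].

## 2 Definitions and results

#### Embeddings and distortion

Trees are finite, have edge lengths, and may contain Steiner nodes. We regard their edges as intervals, and $[p,p']$ denotes the path between two points. A *tree for* a metric $(X,d)$ is a tree $T$ with a placement of $X$ in $T$ such that $d_T\ge d$ on $X$. A probabilistic embedding with *distortion* $D$ is a random tree for $X$ with $\mathbb E\,d_T(p,p')\le D\,d(p,p')$ for all $p,p'\in X$. A graph with edge lengths carries its shortest path metric, and for such a metric it suffices to check this inequality on edges.

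In MCCT we are given $(X,d)$ and rational demands $w\ge0$. We choose a spanning tree on $X$, with edge lengths given by $d$, to minimize $\sum w(p,p')\,d_T(p,p')$. By Gupta's theorem [Gup01], any tree for $X$ can be turned into such a spanning tree while increasing distances by a factor of at most $8$. In particular, Theorem 1.1 also holds if Steiner nodes are forbidden.

#### Unique games

A *unique game* has a vertex set $A$, a label set $[R]$, and a rational distribution on constraints $(a,a',\pi)$, where $a\ne a'$ and $\pi$ is a permutation of $[R]$. A labeling $L:A\to[R]$ satisfies the constraint if $L(a')=\pi(L(a))$. The *value* is the largest weight satisfied by one labeling. We write $\nu$ for the law of a uniformly random endpoint of a random constraint.

**Theorem 2.1 ([OAI26]).** *For all $\varepsilon,\delta\in(0,1/2)$ there is $R$ such that it is NP-hard to distinguish unique games on $[R]$ of value at least $1-\varepsilon$ from those of value at most $\delta$.*

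A game is *uniformly $(1-\varepsilon)$-satisfiable* if there is a random labeling $L$ such that each $L(a)$ is uniform on $[R]$ and each constraint holds with probability at least $1-\varepsilon$. Appendix B proves the following.

**Theorem 2.2.** *For all $\varepsilon,\delta\in(0,1/2)$ there is $R$ such that it is NP-hard to distinguish uniformly $(1-\varepsilon)$-satisfiable games on $[R]$ from games of value at most $\delta$.*

#### Main results

For each power of two $\kappa\ge2$ we give two polynomial-time reductions. The first starts from Theorem 2.2 and produces a metric whose optimal distortion is either at most $8c$ or at least $c(\kappa/80-1)/12$, where $c$ depends only on $\kappa$. The second starts from Theorem 2.1 and produces an MCCT instance whose optimum is either at most $104$ or at least $\kappa/80-1$. Throughout,
$$q=\kappa^2,\qquad m=\kappa^3,\qquad N=q^m .$$

## 3 Components of the reduction

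The reduction has two components, strands and clouds. We state their properties here and then combine them. The proofs for strands are in Section 4, and the proof for clouds is in Appendix A.

### 3.1 Strands

Let $H_0$ be a simple $4$-regular graph. Its girth will be chosen last, and it can be made arbitrarily large [ES63]. Obtain $H$ by subdividing each edge of $H_0$ into $q$ edges. Then
$$|V(H)|/|E(H)|=1-1/(2q).\tag{1}$$

Let $\Theta$ be the set of words of length at most $N$ over $V(H)$, and write $\theta|\ell$ for the prefix of $\theta$ of length $\ell$. A *random strand* is a word of length $N$ with independent letters, each a uniformly random endpoint of a uniformly random edge of $H$.

**Definition 3.1 (Twins and test pairs).** For a *scale* $r\in\{1,q,\dots,q^{m-1}\}$, choose $\ell_0$ uniformly among the multiples of $qr$ in $[0,N)$. Call the positions
$$\ell_0+(z-1)r+1,\qquad z=1,\dots,q/2,$$
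*active*. The *twins* $\theta,\theta'$ are random strands generated independently at each position. At an active position, $(\theta_i,\theta'_i)$ is a uniformly random oriented edge of $H$. At every other position, $\theta_i=\theta'_i$. For $0\le z\le q$ put
$$v_z=\theta|(\ell_0+zr),\qquad v'_z=\theta'|(\ell_0+zr).$$

To draw a *test pair* $(r,v,v')$, choose the scale $r$ uniformly and draw twins. Take $z=q$ with probability $1/2$, and otherwise take $z$ uniform in $\{1,\dots,q/2\}$. Set $(v,v')=(v_z,v'_z)$. Note that $v$ and $v'$ have the same law.

Next we define the rounding. Put $p_k=2k^2/q^2$ for $0\le k\le q/2$, and $p_k=1-p_{q-k}$ for $q/2<k\le q$. Let $\Omega_0=\{0,1\}^{2\log_2q}$, with the uniform measure. Choose $g:V(H)\times\Omega_0\to V(H_0)$ as follows. If $u$ lies $k$ steps along the subdivided edge from $y_0$ to $y_1$, then $g(u,\cdot)$ equals $y_1$ with probability $p_k$ and equals $y_0$ otherwise.

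Let $\Omega=\Omega_0^N$, and extend $g$ to words by $g(\theta,\omega)=(g(\theta_i,\omega_i))_{i\le|\theta|}$. The rounded words are nodes of the prefix tree $S$ of words of length at most $N$ over $V(H_0)$. The edges of $S$ have length $1$. Observe that $\Omega$ does not depend on $H_0$.

**Lemma 3.2 (Test pairs have close roundings).** *For every test pair $(r,v,v')$ there is a rational coupling $\mu_{r,v,v'}$ of two uniform elements $\omega,\omega'$ of $\Omega$ such that*
$$\mathbb E\,d_S\big(g(v,\omega),g(v',\omega')\big)\le3\kappa r .$$

We now describe the maps to which our lower bound applies. For a map $F$ from $\Theta$ into a tree $T$, write $d_F(\theta,\theta')=d_T(F(\theta),F(\theta'))$.

**Definition 3.3.** For a positive integer $W$, the map $F$ is *$W$-spread* if

- (a) $d_F(\theta,\theta')\ge\big||\theta|-|\theta'|\big|$ for all $\theta,\theta'$, and
- (b) whenever $|\theta|=|\theta'|=\ell\ge i$ and $d_F(\theta,\theta')\le\ell-i+1$, we have $d_H(\theta_i,\theta'_i)\le W$.

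The *excess* of $F$ is the following nonnegative quantity, where $\theta$ is a random strand:
$$\operatorname{exc}(F)=\mathbb E\Big[\sum_{\ell=1}^N d_F\big(\theta|(\ell-1),\theta|\ell\big)-d_F(\emptyset,\theta)\Big].$$

**Lemma 3.4 (Rigidity).** *Suppose the girth of $H_0$ is at least a threshold depending only on $q$ and $W$. Then every $W$-spread map $F$ satisfies*
$$\frac{\operatorname{exc}(F)}N+\mathbb E_{(r,v,v')}\,\frac{\min\{d_F(v,v'),\,qN\}}{\kappa r}\ \ge\ \frac\kappa{80}.$$

### 3.2 Clouds

For $x\in\Omega^R$, obtain $x^{(i)}$ by resampling its $i$th entry. For a permutation $\pi$, define $x^\pi$ by $(x^\pi)_{\pi(i)}=x_i$.

**Lemma 3.5 (Clouds are hard to split).** *For every $\beta\in(0,1/2)$ there is $\delta\in(0,1/2)$, depending only on $\beta$ and $|\Omega|$, with the following property. For every unique game of value at most $\delta$ and every $f:A\times\Omega^R\to\{0,1\}$,*
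$$\Pr[f(a,x)\ne f(a,x^*)]\le\beta+\beta R\,\Pr[f(a,x)\ne f(a,x^{(i)})]+\Pr[f(a,x)\ne f(a',x^\pi)].$$
*Here $x,x^*,i$ are independent and uniform. In the first two probabilities $a\sim\nu$, and in the last $(a,a',\pi)$ is a random constraint.*

### Putting the components together

Given $\kappa$, we fix the remaining constants in this order.

1. Set $\varepsilon=\beta=1/(16qN)$, and take $\delta$ from Lemma 3.5.
2. Take $R$ from Theorem 2.1 or Theorem 2.2.
3. Set $\rho=\varepsilon/R$, $\ c=4N/\rho$ and $W=qNc/(2\rho)$. Both $c$ and $W$ are integers.
4. Choose $H_0$ with the girth required by Lemma 3.4.

**The graph $\Gamma$.** Fix a unique game on $[R]$. The graph $\Gamma$ has a vertex $(\theta,a,x)$ of *height* $|\theta|$ for every nonempty $\theta\in\Theta$, every $a\in A$ and every $x\in\Omega^R$. It also has a terminal $s$ of height $0$ and a terminal $t$ of height $2N$. We interpret $(\emptyset,a,x)$ as $s$. There are two kinds of edges.

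*Vertical edges.* For $|\theta|=\ell\ge1$, join $(\theta|(\ell-1),a,x)$ to $(\theta,a,x)$ by an edge of length $1$. If $\ell=N$, also join $(\theta,a,x)$ to $t$ by an edge of length $N$.

*Side edges.* Join distinct vertices $p=(\theta,a,x)$ and $p'=(\theta',a',y)$ of equal height whenever $d_H(\theta_i,\theta'_i)\le q$ for all $i$. The *budget* $b(p,p')$ of this edge is $2\rho$ plus the smallest applicable number among the following:

- (i) $2N$, always;
- (ii) $\frac1R\sum_{j=1}^R d_S\big(g(\theta,x_j),g(\theta',y_j)\big)$, if $a=a'$;
- (iii) $2\varepsilon N$, if $\theta=\theta'$ and, in one of the two orderings of $p,p'$, some constraint $(a,a',\pi)$ has $y=x^\pi$.

The edge has length $b(p,p')/c$, which lies in $[2\rho/c,\ \rho]$. We put $b(p,p)=0$.

The graph has polynomial size. Height is a $1$-Lipschitz function on it, and $d_\Gamma(s,t)=2N$.

**The tests.** Draw a test pair $(r,v,v')$. We define three random pairs of vertices, each of which is either a side edge or a repeated vertex.

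- The *cross pair* is $(v,a,x),(v',a,y)$, where $a\sim\nu$ and the pairs $(x_j,y_j)$ are independent with law $\mu_{r,v,v'}$.
- The *noise pair* is $(v,a,x),(v,a,x^{(i)})$, where $a\sim\nu$ and $x,i$ are uniform.
- The *constraint pair* is $(v,a,x),(v,a',x^\pi)$, where $(a,a',\pi)$ is a random constraint and $x$ is uniform.

For a function $\phi$ on these pairs, define the linear functional
$$\Phi(\phi)=\mathbb E\,\frac{\phi(\text{cross})}{\kappa r}+\frac RN\,\mathbb E\,\phi(\text{noise})+\frac1{\varepsilon N}\,\mathbb E\,\phi(\text{constraint}).$$

**Lemma 3.6 (Completeness).** *We have $\Phi(b)\le10$. Moreover, every labeling $L$ gives a tree $T_L$ for $\Gamma$ with the following properties.*

1. *Vertical edges of length $1$ are stretched to at most $3$, and those of length $N$ to at most $4N$. Every vertex other than $t$ is within $2N$ of $s$ and within $4N$ of $t$.*
2. *If $L$ satisfies constraints of weight at least $1-\varepsilon$, then $\Phi(d_{T_L})\le10$.*
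3. *If a random $L$ witnesses uniform $(1-\varepsilon)$-satisfiability, then $\mathbb E\,d_{T_L}(p,p')\le b(p,p')$ for every side edge.*

*Proof.* Any $\phi$ satisfying
$$\mathbb E[\phi(\text{cross})\mid r]\le2\rho+3\kappa r,\quad \mathbb E\,\phi(\text{noise})\le2\rho+\tfrac{2N}R,\quad \mathbb E\,\phi(\text{constraint})\le2\rho+2\varepsilon N\tag{2}$$
has $\Phi(\phi)\le4+3+3=10$. For $\phi=b$, the first bound follows from (ii) and Lemma 3.2. The second follows from (ii), since at most one summand is nonzero. The third follows from (iii).

To build $T_L$, start with $S$ and place $s$ at its root. Attach $t$ to the root by an edge of length $2N$. Attach each $(\theta,a,x)$ as a leaf to the node $g(\theta,x_{L(a)})$, by an edge of length $\rho$.

To see that $T_L$ does not contract, fix any $a_0,x_0$ and associate each node $\sigma$ of $S$ with the vertex $(\sigma,a_0,x_0)$. Edges of $S$ then correspond to vertical edges. Rounding moves each letter by at most $q$, so each leaf edge corresponds to a side edge or to a repeated vertex. Thus every edge of $T_L$ is at least as long as the $\Gamma$-distance between the vertices associated with its ends.

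Property 1 holds because $g$ commutes with taking prefixes. For a side edge,
$$d_{T_L}(p,p')=2\rho+d_S\big(g(\theta,x_{L(a)}),\,g(\theta',y_{L(a')})\big),$$
and the second term is at most $2N$.

For property 2 we check (2). In a cross pair, $(x_{L(a)},y_{L(a)})$ has law $\mu_{r,v,v'}$. In a noise pair, the second term vanishes unless $i=L(a)$. In a constraint pair, it vanishes if the constraint is satisfied.

For property 3, the expectation of the second term equals (ii) when $a=a'$, because $L(a)$ is uniform. When (iii) applies, the second term vanishes with probability at least $1-\varepsilon$. ∎

Given a tree $T$ for $\Gamma$, let $F_{a,x}(\theta)$ be the position of $(\theta,a,x)$ in $T$. Put $\operatorname{exc}(T)=\mathbb E\operatorname{exc}(F_{a,x})$, where $a\sim\nu$ and $x$ is uniform.

**Lemma 3.7 (Soundness).** *If the game has value at most $\delta$, then every tree $T$ for $\Gamma$ satisfies*
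$$\operatorname{exc}(T)/N+\Phi(d_T)\ge\kappa/80-1 .$$

*Proof.* We first check that each $F_{a,x}$ is $W$-spread. Condition (a) holds because height is $1$-Lipschitz.

For (b), there is a path in $\Gamma$ of length at most $\ell-i+1\le N$ between $(\theta,a,x)$ and $(\theta',a,x)$. It is too short to visit $t$ or any vertex of height below $i$, so all its vertices have an $i$th letter. Vertical edges preserve this letter. The path has at most $Nc/(2\rho)$ side edges, and each moves the letter by at most $q$. The total movement is therefore at most $W$.

We may assume $\Phi(d_T)\le\kappa$. Put $U=qN$ and $\bar d=\min\{d_T,U\}$. We claim that clouds are concentrated, in the sense that
$$Z:=\mathbb E\,\bar d\big((v,a,x),(v,a,x^*)\big)\le1/2,\tag{3}$$
where $v$ comes from a test pair, $a\sim\nu$, and $x,x^*$ are independent and uniform.

Place a Poisson process of intensity $1/(2U)$ on $T$. Color each point by the parity of the number of process points between it and a fixed root. Two points at distance $d$ get different colors with probability $(1-e^{-d/U})/2$, which lies between $\min\{d,U\}/(4U)$ and $d/(2U)$. Apply Lemma 3.5 to the coloring of the vertices $(v,\cdot,\cdot)$, and average over $v$ and the process. This gives
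$$Z\le4U\beta+2\beta R\,\mathbb E\,d_T(\text{noise})+2\,\mathbb E\,d_T(\text{constraint})\le4qN\beta+2\beta\kappa N+2\varepsilon\kappa N\le8qN\beta=\tfrac12 .$$

Now draw a cross pair and an independent uniform $x^*$. By the triangle inequality,
$$\bar d\big((v,a,x^*),(v',a,x^*)\big)\le\bar d\big((v,a,x^*),(v,a,x)\big)+d_T(\text{cross})+\bar d\big((v',a,y),(v',a,x^*)\big).$$
The first and last terms each have expectation $Z$, and $\kappa r\ge1$. So after division by $\kappa r$, the left side has expectation at most $\Phi(d_T)+1$. Averaging Lemma 3.4 over the maps $F_{a,x^*}$ finishes the proof. ∎

## 4 Strands and online rounding

In this section we prove Lemmas 3.2 and 3.4.

*Proof of Lemma 3.2.* For $k<q/2$ we have $\sqrt{p_{k+1}}-\sqrt{p_k}=\sqrt2/q$. For $k\ge q/2$ we have $0\le p_{k+1}-p_k\le2/q$ and $\sqrt{p_{k+1}}+\sqrt{p_k}\ge\sqrt2$, so the same difference is at most $\sqrt2/q$. By symmetry this bound also holds with $1-p_k$ in place of $p_k$.

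Hence the rounding laws $P,P'$ of two adjacent letters have affinity
$$\sum_y\sqrt{P(y)P'(y)}=1-\tfrac12\sum_y\big(\sqrt{P(y)}-\sqrt{P'(y)}\big)^2\ge1-2/q^2 .$$
The words $v,v'$ differ in at most $q/2$ positions, and affinity is multiplicative over products. So the joint laws at these positions have affinity $\alpha\ge1-1/q$. Their total variation distance is at most $\sqrt{1-\alpha^2}\le\sqrt{2/q}$.

Couple these joint laws maximally, and round all other positions identically. Then sample $\omega$ and $\omega'$, each conditioned on its rounded word. The rounded words can differ only in their last $qr$ positions. Their expected distance is thus at most $2qr\sqrt{2/q}\le3\kappa r$. ∎

For the lower bound we need a fact about mapping graphs of large girth into trees. In a rooted tree, the *depth* of a point is its distance from the root. Two points are *comparable* if one lies on the path from the root to the other.

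**Lemma 4.1.** *Let $G$ be a graph of girth at least $2^M$, where $M=16q^3Q$, and let $r>0$. Let $\psi$ map $V(G)$ into a rooted tree so that every set of diameter at most $r/2$ contains the images of at most $Q$ vertices. Then at most $|V(G)|+|E(G)|/(4q)$ edges of $G$ have endpoints whose images are comparable and within distance $2q^2r$.*

*Proof.* Let $J$ be the subgraph formed by these edges. Cut the depth axis into intervals of length $8q^3r$ with a uniformly random offset. Each edge of $J$ has its endpoints in different intervals with probability at most $1/(4q)$. Fix an offset for which there are at most $|E(G)|/(4q)$ such edges, and delete them to obtain $J'$. It suffices to show that $J'$ is a forest.

Consider a path in $J'$, and let $u$ be a vertex on it whose image has minimum depth. Adjacent vertices have comparable images. By induction along the path, $\psi(u)$ is therefore a (possibly equal) ancestor of every image on the path. If the path has at least $2^k$ vertices with $k\ge1$, deleting $u$ leaves a subpath with at least $2^{k-1}$ vertices. Repeating this, a path with $2^M$ vertices contains $M+1$ vertices with pairwise comparable images.

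These images lie in one depth interval, and hence on a segment of length at most $8q^3r$. Such a segment is covered by $16q^3$ sets of diameter $r/2$, so it contains the images of at most $M$ vertices. Thus $J'$ has no path with $2^M$ vertices. By the girth assumption it has no cycle. ∎

For twins at scale $r$, define
$$e=\sum_{z=1}^q d_F(v_{z-1},v_z)-d_F(v_0,v_q),\qquad \Delta_z=d_F(v_z,v'_z),$$
and define $e'$ in the same way as $e$ using the $v'_z$. The next lemma says that twins cannot reliably be both straight and close.

**Lemma 4.2 (One scale).** *Let $F$ be $W$-spread, and let $H_0$ have girth at least $2^M$ with $M=32q^35^W$. At every scale $r$, the following event has probability at most $0.9$:*
$$e\le r/2,\qquad e'\le r/2,\qquad\Delta_q\le qr/4,\qquad\Delta_z\le q^2r\ \text{ for all }1\le z\le q/2.\tag{4}$$

*Proof.* Condition on $\ell_0$ and on all inactive letters. This fixes $v_0=v'_0$, and we root $T$ at $o=F(v_0)$. For a word $\theta$ of length at least $\ell_0+r$, let $\hat F(\theta)$ be the point at distance $r/4$ from $F(\theta)$ in the direction of $o$. It exists by condition (a).

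For $1\le z\le q/2$, let $\mathcal E_z$ be the event that $\hat F(v_z)$ and $\hat F(v'_z)$ are comparable and within distance $2q^2r$.

*Step 1: the event (4) implies every $\mathcal E_z$.* By the triangle inequality,
$$d_F(v_0,v_z)+d_F(v_z,v_q)-d_F(v_0,v_q)\le e\le r/2 .$$
In a tree, the left side is twice the distance from $F(v_z)$ to $[o,F(v_q)]$. Hence $\hat F(v_z)\in[o,F(v_q)]$. Likewise $\hat F(v'_z)\in[o,F(v'_q)]$.

By (a), the distance from $\hat F(v_z)$ to $F(v_q)$ is at least $qr/2-r/4>\Delta_q$. Any point of $[o,F(v_q)]$ that is not on $[o,F(v'_q)]$ lies within $\Delta_q$ of $F(v_q)$. So $\hat F(v_z)$ also lies on $[o,F(v'_q)]$, and it is comparable with $\hat F(v'_z)$. Their distance is at most $\Delta_z+r/2\le2q^2r$.

*Step 2: each active letter has a fresh chance to separate the twins.* Condition further on the letters of both twins at the first $z-1$ active positions. This determines $\mathcal E_1,\dots,\mathcal E_{z-1}$. Now $v_z=v_z(u)$ and $v'_z=v'_z(u')$ depend only on the letters $u,u'$ at the $z$th active position.

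Let $G$ be the bipartite double cover of $H$, with vertex set $V(H)\times\{0,1\}$. Its girth is at least that of $H$, and $\{(u,0),(u',1)\}$ is a uniformly random edge of $G$. Define
$$\psi(u,0)=\hat F(v_z(u)),\qquad\psi(u',1)=\hat F(v'_z(u')).$$

If two vertices on the same side of $G$ have $\psi$-images within $r/2$, then the corresponding words have $F$-images within $r$. Apply (b) with $\ell=\ell_0+zr$ and $i=\ell_0+(z-1)r+1$, so that $\ell-i+1=r$. It shows that the two letters are within distance $W$ in $H$. A ball of radius $W$ in $H$ has at most $5^W$ vertices, so Lemma 4.1 applies with $Q=2\cdot5^W$. By (1), the conditional probability of $\mathcal E_z$ is at most
$$1-\frac1{2q}+\frac1{4q}=1-\frac1{4q}.$$

Combining the two steps, (4) has probability at most $(1-1/(4q))^{q/2}\le\exp(-1/8)<0.9$. ∎

*Proof of Lemma 3.4.* Take the girth from Lemma 4.2, and put $\bar\Delta_z=\min\{\Delta_z,qN\}$. Since $qN\ge q^2r$, Lemma 4.2 and Markov's inequality give, at each scale $r$,
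$$0.1\le\frac{4\,\mathbb E e}r+\frac{4\,\mathbb E\bar\Delta_q}{qr}+\sum_{z=1}^{q/2}\frac{\mathbb E\bar\Delta_z}{q^2r}\le\frac{4\,\mathbb Ee}r+\frac8{qr}\,\mathbb E\big[\min\{d_F(v,v'),qN\}\bigm| r\big].\tag{5}$$

For a random strand $\theta$ and $r\in\{1,q,\dots,q^m\}$, let
$$\Lambda_r=\mathbb E\sum_{j=1}^{N/r}d_F\big(\theta|(j-1)r,\ \theta|jr\big).$$
There are $N/(qr)$ choices of $\ell_0$, so $\mathbb Ee/r=q(\Lambda_r-\Lambda_{qr})/N$. Summed over the $m$ scales, the differences $\Lambda_r-\Lambda_{qr}$ telescope to $\Lambda_1-\Lambda_N=\operatorname{exc}(F)$. Average (5) over the scales, and use $q/m=1/\kappa$ and $q=\kappa^2$. We obtain
$$0.1\le\frac4\kappa\cdot\frac{\operatorname{exc}(F)}N+\frac8\kappa\cdot\mathbb E\,\frac{\min\{d_F(v,v'),qN\}}{\kappa r},$$
which implies the lemma. ∎

## 5 Hardness of probabilistic embeddings into trees

In a Yes instance, the side edges of $\Gamma$ have stretch at most $c$, while the vertical edges have stretch only $O(1)$. We balance the two by substituting $\Gamma$ into its vertical edges $c$ times.

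Let $\Gamma_0$ be a single vertical edge of length $2N$, with ends at heights $0$ and $2N$. To obtain $\Gamma_{k+1}$ from $\Gamma_k$, replace each vertical edge $uu'$ by a copy of $\Gamma$. If the edge has length $2N\sigma$ and $u$ is its lower end, scale the copy by $\sigma$ and identify $s$ with $u$ and $t$ with $u'$. Side edges are kept unchanged. Since $c$ is a constant, $\Gamma_c$ has polynomial size.

Heights extend to $\Gamma_k$ so that side edges are level and each vertical edge has length equal to its height difference. The two terminals of a copy of scale $\sigma$ are therefore at distance exactly $2N\sigma$. Since a copy meets the rest of the graph only at its terminals, substitution preserves the distances between old vertices, and each copy carries the metric $\sigma d_\Gamma$.

**Lemma 5.1 (Upper bound).** *If the game is uniformly $(1-\varepsilon)$-satisfiable, then $\Gamma_c$ embeds probabilistically into trees with distortion at most $8c$.*

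*Proof.* We construct random trees $T_k$ for $\Gamma_k$ in which the expected stretch is at most $c$ on side edges and at most $1+7k$ on vertical edges. Take $T_0=\Gamma_0$.

Given $T_k$, treat each vertical edge $uu'$ of $\Gamma_k$, of length $2N\sigma$, as follows. Draw a fresh $T_L$ as in Lemma 3.6(3), scale it by $\sigma$, and make two copies $T^-$ and $T^+$. Glue the point $s$ of $T^-$ to $u$, and the point $t$ of $T^+$ to $u'$. Choose an independent uniform threshold $\tau\in(0,2N)$. Place a vertex of the new copy of $\Gamma$ in $T^-$ if its height in $\Gamma$ is below $\tau$, and in $T^+$ otherwise. Unused nodes become Steiner nodes.

The result $T_{k+1}$ is a tree. It does not contract, because its pieces do not contract and they meet at vertices of $\Gamma_k$. Distances between old vertices are unchanged. The ends of a new side edge lie in the same piece, so its expected stretch is at most $c$ by Lemma 3.6(3).

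Consider a new vertical edge of length $\sigma\ell$, where $\ell\in\{1,N\}$. Its ends lie in different pieces with probability $\ell/(2N)$. In that case their distance is at most $d_{T_k}(u,u')+6N\sigma$ by Lemma 3.6(1). Otherwise their distance is at most $4\sigma\ell$. The expected distance is thus at most
$$\frac\ell{2N}\big((1+7k)\,2N\sigma+6N\sigma\big)+4\sigma\ell=\big(1+7(k+1)\big)\sigma\ell .$$
At $k=c$, all edges have expected stretch at most $8c$. ∎

**Lemma 5.2 (Lower bound).** *If the game has value at most $\delta$, then every probabilistic embedding of $\Gamma_c$ into trees has distortion $D\ge c(\kappa/80-1)/12$.*

*Proof.* Let $T$ be the random tree, and consider any copy of $\Gamma$, of scale $\sigma$. Dividing the lengths of $T$ by $\sigma$ gives a tree $T'$ for $\Gamma$. Since $d_\Gamma\le b/c$ on the pairs used by $\Phi$,
$$\mathbb E\,\Phi(d_{T'})\le D\,\Phi(b)/c\le10D/c .$$
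Lemma 3.7 then gives
$$\mathbb E\operatorname{exc}(T')\ge N\big(\kappa/80-1-10D/c\big).\tag{6}$$

A *random route* in $\Gamma$ is obtained by drawing $a\sim\nu$, a uniform $x$, and a random strand $\theta$. It visits $(\theta|\ell,a,x)$ for $\ell=0,\dots,N$ and then $t$. By the triangle inequality, the expected sum of $T'$-distances along it is at least $d_{T'}(s,t)+\operatorname{exc}(T')$.

Let $P_0$ be the single edge of $\Gamma_0$. Obtain $P_{k+1}$ by replacing each edge of $P_k$ with an independent random route through its copy of $\Gamma$. These choices are independent of $T$. Let $\Pi_k$ be the expected sum of the $T$-distances over the edges of $P_k$.

Each $P_k$ has length $2N$, so the scales of the copies along it sum to $1$. By (6),
$$\Pi_{k+1}\ge\Pi_k+N\big(\kappa/80-1-10D/c\big).$$
Finally, $\Pi_0\ge0$ and $\Pi_c\le2ND$. Summing over $k<c$ gives $2D\ge c(\kappa/80-1)-10D$. ∎

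*Proof of Theorem 1.1.* Choose $\kappa$ with $\kappa/80-1>96K$, and let $c_K=8c$. By Theorem 2.2 and Lemmas 5.1 and 5.2, it is NP-hard to decide whether $\Gamma_c$ has distortion at most $c_K$ or more than $Kc_K$.

To handle outliers, we may assume $\eta<1$. Let $n_0=|V(\Gamma_c)|$, and take $n_1=n_0^{\lceil2/\eta\rceil}$ disjoint copies of $\Gamma_c$. Join one vertex of each copy to a new center by a unit edge. The resulting metric has $n\le n_1^{1+\eta}$ points.

In the Yes case, joining the random trees in the same way gives distortion at most $c_K$. In the No case, $n^{1-\eta}<n_1$, so deleting $n^{1-\eta}$ points leaves some copy intact. That copy needs distortion more than $Kc_K$. ∎

## 6 Application to MCCT

For MCCT we need neither substitution nor uniform satisfiability.

*Proof of Theorem 1.2.* Build $\Gamma$ from a game given by Theorem 2.1. Define demands $w$ so that, for every metric $\phi$ on $V(\Gamma)$,
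$$\sum w(p,p')\,\phi(p,p')=\Phi(\phi)+\frac1N\,\mathbb E\sum_{\ell=1}^N\phi\big((\theta|(\ell-1),a,x),(\theta|\ell,a,x)\big).$$
Here $\theta$ is a random strand, $a\sim\nu$, and $x$ is uniform. The right side is a nonnegative rational combination of distances, and its coefficients can be computed in polynomial time.

If the game has value at least $1-\varepsilon$, Lemma 3.6 gives a tree for $\Gamma$ of cost at most $10+3=13$. Removing its Steiner nodes gives a spanning tree of cost at most $104$.

If the game has value at most $\delta$, every spanning tree $T$ has cost at least $\Phi(d_T)+\operatorname{exc}(T)/N$. By Lemma 3.7 this is at least $\kappa/80-1$. Choose $\kappa$ so that $\kappa/80-1>104K$. ∎

## 7 Open questions

- Our argument excludes every constant factor but gives no explicit growing one. How fast must the approximation factor grow with $n$?
- Do constant-factor approximations exist for planar metrics, or for metrics of bounded doubling dimension?
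- Can Theorem 1.1 be proved from Label Cover without passing through unique games?

## Appendix A: Missing proof from Section 3

We use Friedgut's theorem [Fri98]: a Boolean function on the uniform cube with total influence at most $I$ agrees, outside a set of measure $\gamma$, with a function of a number of bits that is bounded in terms of $I$ and $\gamma$.

*Proof of Lemma 3.5.* Write $\Omega=\{0,1\}^B$ and $f_a=f(a,\cdot)$. Put
$$I_a=\sum_{i=1}^R\Pr[f_a(x)\ne f_a(x^{(i)})],\qquad V_a=\Pr[f_a(x)\ne f_a(x^*)]\le\tfrac12 .$$
The influence of any bit in entry $i$ is at most twice the $i$th summand of $I_a$. To see this, compare both $x$ and its flipped version with the same resampled point. Hence $f_a$ has total influence at most $2BI_a$.

Call $a$ *tame* if $I_a\le1/\beta$. By Friedgut's theorem, for tame $a$ the function $f_a$ is $\beta/8$-close to a function of the entries in a set $J_a\subseteq[R]$. Here $1\le|J_a|\le J$ for some $J=J(B,\beta)$. Set $\delta=\beta/J^2$.

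Call a constraint $(a,a',\pi)$ *exceptional* if one of its ends is not tame, or if both are tame and $\pi(J_a)$ meets $J_{a'}$. The first kind has weight at most $2\beta\,\mathbb E_{a\sim\nu}I_a$, by Markov's inequality. Labeling each tame $a$ by a random element of $J_a$ satisfies a constraint of the second kind with probability at least $1/J^2$. So the second kind has weight at most $J^2\delta=\beta$.

For any other constraint, the approximations of $f_a(x)$ and $f_{a'}(x^\pi)$ depend on disjoint entries of $x$, so they are independent. Let $\alpha,\alpha'$ be the means of $f_a,f_{a'}$. Accounting for four approximation errors,
$$\Pr[f_a(x)\ne f_{a'}(x^\pi)]\ge\alpha(1-\alpha')+\alpha'(1-\alpha)-\frac\beta2\ge\frac{V_a+V_{a'}}2-\frac\beta2 .$$
Now average over the constraints, using $V_a\le1/2$ on the exceptional ones. We get
$$\mathbb E_{a\sim\nu}V_a\le\Pr[f(a,x)\ne f(a',x^\pi)]+\beta+\beta\,\mathbb E_{a\sim\nu}I_a ,$$
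which is the claimed inequality. ∎

## Appendix B: Uniformly satisfiable unique games

We prove Theorem 2.2 by running the reduction of [OAI26] on suitable inputs and randomizing its honest labeling. A *parity instance* is a weighted list of linear equations over $\mathbb F_2$, each on three distinct variables. Its value is the largest weight satisfied by one assignment.

### B.1 Parity instances

**Lemma B.1.** *For every rational $\zeta\in(0,1/2)$, it is NP-hard to distinguish parity instances of value at most $1/2+\zeta$ from those admitting a random assignment that satisfies each equation with probability at least $1-\zeta$.*

*Proof.* We recall Håstad's reduction [Hås01]. It starts from a bipartite game with projection constraints $\pi:Y\to Y'$. The variables are the entries of folded tables $B_u:\mathbb F_2^Y\to\mathbb F_2$ and $A_{u'}:\mathbb F_2^{Y'}\to\mathbb F_2$. For a random constraint $(u,u',\pi)$, it writes the equation
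$$A_{u'}(f)+B_u(h)+B_u(h+f\circ\pi+e)=0 .$$
Here $f,h$ are uniform, and the bits of $e$ are independent and equal to $1$ with probability $\zeta/2$.

Håstad's analysis shows that the system has value at most $1/2+\zeta/4$ whenever the value of the game is below a positive threshold depending only on $\zeta$. For suitable constant label sets, it is NP-hard to distinguish games below this threshold from satisfiable games, by the PCP theorem and [Raz98].

Before applying the reduction, replace $Y$ by $Y\times[n']$ and let the projections ignore the second coordinate. This preserves the value of the game. Keep only those equations for which every row $\{y\}\times[n']$ of $e$ contains at least one and at most $\zeta n'$ ones. For a large constant $n'$, this removes weight at most $\zeta/4$. In the No case, the remaining system therefore has value at most $1/2+\zeta$. In every remaining equation $f\circ\pi+e$ is nonconstant, so the three variables are distinct.

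In the Yes case, let $L$ satisfy the game and choose $j\in[n']$ uniformly. Set $A_{u'}(f)=f(L(u'))$ and $B_u(h)=h(L(u),j)$. An equation fails exactly when $e(L(u),j)=1$, which has probability at most $\zeta$. ∎

### B.2 The matrix test

Fix a parity instance, an integer $k$, finite $\mathbb F_2$-vector spaces $\Sigma\subseteq\mathcal V$, and a distribution $\mu$ on $\mathcal V$. For a tuple $\mathbf e=(e_1,\dots,e_k)$ of equations, let $\mathcal A_{\mathbf e}$ be the product of their $k$ solution planes. A *table* is a pair $(\mathbf e,P)$, where $P:\mathcal A_{\mathbf e}\to\mathcal V$ is affine.

At each position $i$, the linear part of $P$ has rank $0$, $1$ or $2$ on the $i$th plane. In the rank-one case, $P$ depends on that plane through exactly one of its three variables. The *key* of the table records, at each position, nothing, that variable, or the equation $e_i$, according to the rank. It also records the affine map that $P$ induces on the values of the recorded items.

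A function $F$ from tables to $\Sigma$ is *admissible* if it depends only on the key and satisfies $F(\mathbf e,P+h)=F(\mathbf e,P)+h$ for every constant $h\in\Sigma$.

The *matrix test* independently draws $k$ equations $\mathbf e$, a uniform affine map $P$, a vector $y\sim\mu$, and a uniform affine function $l:\mathcal A_{\mathbf e}\to\mathbb F_2$. It accepts if
$$F(\mathbf e,P)=F(\mathbf e,P+l\,y).$$

The group $\Sigma$ acts freely on keys by adding constants. After we choose one representative per orbit, admissible functions correspond to labelings of the orbits by $\Sigma$. The test then becomes a game of polynomial size with translation constraints, possibly including loops.

The following statement collects what we import from [OAI26]. Parts 1 and 2 come from its latent alphabet gadget lemma, and part 3 is its soundness analysis of the matrix test.

**Theorem B.2 ([OAI26]).** *There is an absolute constant $\zeta_0>0$ such that for every rational $p>0$ there exist $k$, spaces $\Sigma\subseteq\mathcal V$, a rational distribution $\mu$ on $\mathcal V$, and a map $C:\mathcal V\to\Sigma$ with the following properties.*

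1. *$C(w+h)=C(w)+h$ for all $w\in\mathcal V$ and $h\in\Sigma$.*
2. *$\Pr[C(w+y)\ne C(w)]\le p$, for uniform $w\in\mathcal V$ and independent $y\sim\mu$.*
3. *On every parity instance of value at most $1/2+\zeta_0$, every admissible function passes the matrix test with probability less than $0.99$.*

### B.3 Proof of Theorem 2.2

Fix small $p>0$ and $\zeta\in(0,\zeta_0]$, to be specified below, and apply the matrix test to an instance from Lemma B.1. Delete all constraints whose vector $y$ satisfies
$$\Pr_w[C(w+y)\ne C(w)]>200p .$$
By part 2 and Markov's inequality, this removes weight at most $1/200$. In the No case, the remaining game has value at most $0.99/0.995<0.995$.

In the Yes case, draw the random assignment $\sigma$ of Lemma B.1 and an independent uniform $w_0\in\mathcal V$. For each key, evaluate its affine map at $\sigma$, obtaining a vector $w$. If $\sigma$ violates an equation recorded in the key, use a fixed solution of that equation at that position instead. Assign to the key the value $C(w+w_0)$.

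By part 1, this function is admissible and each of its values is uniform on $\Sigma$. Fix a remaining constraint, given by $(\mathbf e,P,y,l)$. With probability at least $1-k\zeta$, the assignment $\sigma$ satisfies all equations of $\mathbf e$. For any such $\sigma$, the two values compared are
$$C\big(P(\sigma)+w_0\big)\qquad\text{and}\qquad C\big(P(\sigma)+w_0+l(\sigma)y\big).$$
They differ with probability at most $200p$ over $w_0$. So each constraint fails with probability at most $k\zeta+200p$.

It remains to reduce the soundness. Subdivide each constraint by a new vertex, placing an equality constraint on the first half and the original translation on the second. The game is now bipartite and has no loops. In the No case its value is at most $1-1/400$. In the Yes case, give each new vertex the label of its first neighbor. This preserves both the uniform marginals and the bound on each failure probability.

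Finally, take the $j$-fold parallel repetition. By Rao's theorem [Rao11], a projection game of value at most $1-1/400$ has $j$-fold value at most $2^{-\Omega(j)}$, independently of its label set. So some $j$ depending only on $\delta$ gives value at most $\delta$ in the No case. In the Yes case, use independent copies of the random labeling in the $j$ coordinates. Every label is then uniform on $\Sigma^j$, and every constraint fails with probability at most $j(k\zeta+200p)$.

Choose $j$ first, then $p\le\varepsilon/(400j)$, which determines $k$, and then $\zeta\le\min\{\zeta_0,\ \varepsilon/(2jk)\}$. Each constraint now fails with probability at most $\varepsilon$, as required. ∎
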